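\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\makeatletter
\def\@seccntformat#1{\csname the#1\endcsname.\hspace{2ex}}
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}{2ex}{0ex}{\normalsize\bfseries}}
\@addtoreset{equation}{subsection}
\makeatother
\renewcommand{\theequation}{\thesubsection.\arabic{equation}}
\newtheoremstyle{thm}{1em}{3pt}{\itshape}{}{\bfseries}{. ---}{0.5em}{}
\swapnumbers
\theoremstyle{thm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
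\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OR}{\mathcal{O}_{\mathbb{R}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title{Archimedean companions of pure $\ell$-adic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach complex cohomology groups to pure lisse $\ell$-adic sheaves on
smooth projective varieties over $\overline{\mathbb F}_p$. They carry
pullbacks, pushforwards and cup products, have the $\ell$-adic dimensions and
Frobenius polynomials, and satisfy the Hodge--Riemann relations. The sheaves
are not assumed to be of geometric origin.
\end{abstract}

\section*{Introduction}
The six operations on $\ell$-adic sheaves reproduce much of the theory of
Hodge modules \cite{Sa}: weights, the hard Lefschetz theorem and the
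decomposition theorem \cite{D,BBD}. What they lack is a polarization. Serre
\cite{Se} showed what one would give, and Grothendieck \cite{G} conjectured its
positivity on algebraic cycles. This is known in special cases, such as
surfaces and, modulo numerical equivalence, abelian fourfolds \cite{Anc}.
Scholze \cite[\S9]{Sc} predicts a Weil cohomology at the archimedean place.
The six functor formalisms discussed by Abe \cite[\S6]{A1} are \'etale, motivic
or $p$-adic, and the theory of companions \cite{L,Dr,A2,Ke} likewise moves a
pure sheaf only among the finite places. In this paper we move its cohomology,
with its functoriality, to the infinite place, and we show that the result is
polarized.

Let us state the result. Let $X$ be a smooth projective variety over
$\overline{\mathbb F}_p$. A \emph{coefficient} on $X$ is a tensor product
\begin{equation*}
 \E=g_1^*E_1\otimes\dots\otimes g_m^*E_m\qquad(m\geq0),
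\end{equation*}
where $g_j\colon X\to S_j$ is a morphism to a smooth projective variety and
$E_j$ is an irreducible pure lisse $\overline\Q_\ell$-sheaf on $S_j$. The
presentation is part of the data. The \emph{basic operations} on the groups
$H^*(X,\E)$ are the following:
\begin{itemize}
 \item pullback $f^*$ and pushforward $f_*$ along any morphism $f$;
 \item permutation of the factors of $\E$, insertion
  $\overline\Q_\ell\to g^*E\otimes g^*E^\vee$, and contraction
  $g^*E\otimes g^*E^\vee\to\overline\Q_\ell$;
 \item the Lefschetz operator $L$ of an ample class, and its dual operator
  $\Lambda_L$.
\end{itemize}
With the K\"unneth isomorphism, they generate the cup products and the cycle
classes.

\begin{thm*}
There exist a valuation ring $\OO$ with
$\overline\Q\subset\OO\subset\overline\Q_\ell$, a homomorphism
$\chi\colon\OO\to\C$, and graded complex vector spaces $H^*_\infty(X,\E)$ with
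K\"unneth isomorphisms and basic operations, such that the following holds.
\begin{enumerate}
 \item We have $\dim H^n_\infty(X,\E)=\dim H^n(X,\E)$. Every $\Q$-linear
  relation among composites of basic operations on $H^*$ holds on
  $H^*_\infty$. If such a composite is an endomorphism, its $\ell$-adic trace
  lies in $\OO$, and $\chi$ sends it to the trace on $H^*_\infty$.
 \item There are antilinear maps
  $J\colon H^n_\infty(X,\E)\to H^n_\infty(X,\E^\vee)$ with $J^2=(-1)^n$, which
  commute with the basic operations and the K\"unneth isomorphisms.
 \item Let $d=\dim X$ and let $L$ be ample. If $x\in H^n_\infty(X,\E)$ is
  primitive and nonzero, then
  \begin{equation*}
   (-1)^{n(n-1)/2}\int_X x\cup Jx\cup L^{d-n}>0.
  \end{equation*}
 \item Suppose that an irreducible pure lisse sheaf $E$ on $X$ is defined over
  $\mathbb F_q$. Then it has an archimedean Frobenius structure whose
  characteristic polynomials, on the stalks and on $H^n_\infty(X,E)$, are the
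  images under $\chi$ of the $\ell$-adic ones
  {\normalfont(see \ref{frob})}.
\end{enumerate}
\end{thm*}

On the way, we polarize the cohomology of every pure perverse sheaf on a
possibly singular projective variety (Theorem \ref{perv}).

The main obstacle comes from the coefficients. For the constant sheaf,
pullbacks and cup products are algebraic correspondences. A pure sheaf on a
variety of dimension at least $2$ is not known to be of geometric origin
(cf.\ \cite{Dr}), so no cycle represents these maps. Instead, we realize any
finite diagram of pullbacks inside the cohomology of one large variety, and
recover it from the behavior of the Hodge star at the boundary of the ample
cone. The delicate point is that the numbers which appear at the boundary
might be infinite for $\chi$. We bound them by an Alexandrov--Fenchel
inequality for determinants of cohomology (Lemma \ref{boundary}).

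Several of our tools have precedents. Bloch and Gieseker \cite{BG} deduced a
sign from the hard Lefschetz theorem. Algebras generated by $L$ and $\Lambda_L$
are studied in \cite{Kl,An,LL}. Signatures are transported by continuity in
\cite{dCM}. The passage to the quotient by the radical of the trace follows
Jannsen \cite{J}.

We should also say what is not proved. A nonzero $\ell$-adic operator might
become zero on $H^*_\infty$. Thus we obtain only non-strict inequalities in
$\ell$-adic cohomology, and we prove neither the standard conjectures nor the
semisimplicity of Frobenius there. We do not show that $\chi$ is unique, and we
do not construct a six functor formalism on all varieties.

The paper is arranged as follows. In \S\ref{sec1} we construct $\chi$ from the
hard Lefschetz theorem. In \S\ref{sec2} we pass from real eigenvalues to
Hermitian matrices, and in \S\ref{sec3} we polarize the cohomology of a single
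perverse sheaf. Pullbacks and pushforwards are treated in \S\ref{sec4}, and the
theorem is proved in \S\ref{sec5}. Finally, \S\ref{sec6} gives some examples.

\subsection*{Conventions and notations}\mbox{}\\
\indent
Schemes are over $k=\overline{\mathbb F}_p$, and varieties are irreducible. We
fix $\ell\neq p$, put $F=\overline\Q_\ell$, and trivialize Tate twists. A
complex is \emph{pure} if it is a direct summand of the base change of a pure
complex over a finite field. We use two results on a pure perverse sheaf $K$ on
a projective scheme $X$ \cite[5.4.5, 5.4.10]{BBD}. First, a proper pushforward
of $K$ is a direct sum of shifts of pure perverse sheaves. Second,
$A^j\colon H^{-j}(X,K)\to H^j(X,K)$ is bijective for an ample class $A$.
Divisor classes have rational coefficients. Exterior powers of graded spaces
are formed without Koszul signs.

We use the word \emph{interpolation} for the following fact. If a
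vector-valued polynomial takes values in a $\Q$-subspace at infinitely many
rational points, then its coefficients lie in that subspace.

\section{A real place from the hard Lefschetz theorem}
\label{sec1}

\subsection{}
Let $K$ be a pure perverse sheaf on a projective scheme $X$, and let
$N\to\mathrm{Pic}(X)_\Q$ be a linear map with $\dim N<\infty$. A
\emph{Lefschetz module} is a direct summand $V$ of $H^*(X,K)$ as a graded
module over $\mathrm{Sym}\,N$. An element of $N$ is called ample or semiample
if its image is. By the K\"unneth formula, Lefschetz modules are stable under
tensor products, over $N\oplus N'$. They are therefore stable under exterior
powers, on which $N$ acts by derivations.

We say that $V$ has \emph{amplitude} $m$ if $V^j=0$ for $|j|>m$. A product of
$m$ elements of $N$ is then regarded as a map $V^{-m}\to V^m$. If moreover
$\dim V^{\pm m}=1$, we call $V$ \emph{thin}. In this case the ratio of two such
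products is a scalar.

\begin{lem}\label{descent}
If $L$ is semiample, then $LV$, with $LV^{j-1}$ placed in degree $j$, is a
Lefschetz module. Ample and semiample elements of $N$ remain so.
\end{lem}
\begin{proof}
We may assume that $V=H^*(X,K)$ and that $L$ is the pullback of the hyperplane
class by $\varphi\colon X\to\PP^n$. Let $i\colon H\to\PP^n$ be a general
hyperplane and put $D=\varphi^{-1}(H)$. The universal family of these divisors
is smooth over $X$. By generic local acyclicity \cite[Th.\ finitude,
2.13]{SGA}, restriction to a general member commutes with duality up to the
usual shift. Hence $K|_D[-1]$ is perverse and pure.

Consider the restriction $r\colon H^*(X,K)\to H^*(D,K)$ and the Gysin map $g$.
They are $N$-linear and $gr=L$. It suffices to show that
$H^*(D,K)=\mathrm{Im}\,r\oplus\mathrm{Ker}\,g$. We may check this for each
perverse summand $P$ of a shift of $\varphi_*K$, and we may assume
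$i^*P[-2]\simeq i^!P$. Consider
\begin{equation*}
 H^a(\PP^n,P)\xrightarrow{r}H^a(H,P)\xrightarrow{g}H^{a+2}(\PP^n,P).
\end{equation*}
By Artin vanishing, $r$ is bijective for $a<-1$ and $g$ is bijective for
$a>-1$. By hard Lefschetz, $gr$ is injective for $a\leq-1$ and surjective for
$a\geq-1$. The claim follows.
\end{proof}

We call $LV$ the \emph{descent} by $L$. It lowers the amplitude by one.

\begin{lem}\label{sum}
Let $V$ be thin of amplitude $1$, and let $L,L'$ be semiample. If $L\neq0$ on
$V$, then $L+L'\neq0$ on $V$.
\end{lem}
\begin{proof}
Apply the decomposition theorem to the map $X\to\PP^n\times\PP^{n'}$ defined by
multiples of $L$ and $L'$. It writes $H^*(X,K)$ as a direct sum of graded
$F[L,L']$-modules, on each of which $L+L'$ satisfies hard Lefschetz about some
center. The summand $V^{-1}\oplus V^1$ is indecomposable, so by the
Krull--Schmidt theorem it has the same property.
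\end{proof}

\subsection{}\label{place}
Let $G\subset F^\times$ be the set of ratios $L'/L$, where $L,L'$ are semiample
and nonzero on some thin module of amplitude $1$.

\begin{prop*}
The set $G$ contains $\Q_{>0}$ and is stable under inverses, products and sums.
There are a valuation ring $\OO\subset F$ and a homomorphism
$\chi\colon\OO\to\C$, whose kernel is the maximal ideal, such that
$g/(1+g)\in\OO$ and $\chi(g/(1+g))\in[0,1]$ for every $g\in G$.
\end{prop*}
\begin{proof}
The assertions on $\Q_{>0}$ and on inverses are clear. Let $x=L_1'/L_1$ on
$V_1$ and $y=L_2'/L_2$ on $V_2$. On the descent of $V_1\otimes V_2$ by
$L_1'+L_2$, the class $L_1$ acts as $L_1\otimes L_2$ and the class $L_2'$ acts
as $L_1'\otimes L_2'$. Thus $xy\in G$. Lemma \ref{sum} gives $1+x\in G$, and so
$x+y=x(1+y/x)\in G$.

We now use a theorem of Krivine \cite{Kr}, \cite[5.4.4]{Ma}. Let $T$ be a
subsemiring of a commutative $\Q$-algebra $R$, containing $\Q_{\geq0}$ but not
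$-1$. Suppose that each $x\in R$ satisfies $n\pm x\in T$ for some integer $n$.
Then some ring homomorphism $R\to\R$ is nonnegative on $T$.

Take for $R$ the $\Q$-algebra generated by the elements $u=g/(1+g)$, and put
$T=R\cap(G\cup\{0\})$. Since $0\notin G$, we have $-1\notin T$. The elements
$x$ with $n\pm x\in T$ for some $n$ form a subalgebra, by the identity
\begin{equation*}
 2(n^2\pm xy)=(n+x)(n\pm y)+(n-x)(n\mp y).
\end{equation*}
This subalgebra is $R$, because $u$ and $1-u$ lie in $T$. We get a homomorphism
$R\to\R$, and we extend it to a place of $F$ with values in $\C$ by Chevalley's
theorem.
\end{proof}

We fix $\chi$ from now on, and put $\OR=\chi^{-1}(\R)$. Note that
$\overline\Q\subset\OO$. Also $G\cap\OO\subset\OR$, since $(1+g)(1-u)=1$.

\begin{lem}\label{eigen}
Let $V$ have amplitude $m\geq1$.
\begin{enumerate}
 \item If $V$ is thin, the ratio of two nonzero products of $m$ semiample
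  classes lies in $G$.
 \item Let $\Theta$ be a product of $m-1$ ample classes, and let $A$ be ample.
  Then $\Theta A$ is bijective. For $B\in N$, the eigenvalues of
  $(\Theta A)^{-1}\Theta B$ lie in $\OR$. Their images under $\chi$ are
  positive if $B$ is ample.
\end{enumerate}
\end{lem}
\begin{proof}
For 1, let $A$ be the sum of all the classes involved. Descend by all factors
of a product but one. By Lemma \ref{sum}, replacing the last factor by $A$
multiplies the product by an element of $G$. After $m$ such steps we reach
$A^m$.

For 2, an ample class is injective on $V^{-m}$ and maps onto $V^m$. So descent
reduces us to $m=1$, where $A$ is bijective. We discard $V^0$ and replace $N$
by the span of $A$ and $B$. Adding a multiple of $A$, we may assume that $B$ is
ample. The generalized eigenspace of an eigenvalue $\lambda\neq0$, of dimension
$r$, defines a direct summand of $V$. Its $r$-th exterior power is thin, and
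there $(A+tB)^r=(1+t\lambda)^rA^r$. Hence $\lambda=A^{r-1}B/A^r\in G$. If
$nA-B$ is ample, then likewise $n-\lambda\in G$. Taking
$g=\lambda/(n-\lambda)$ gives $\lambda\in\OO$ and $\chi(\lambda)\in[0,n]$.
Exchanging $A$ and $B$ gives $\lambda^{-1}\in\OO$.
\end{proof}

The next lemma controls the boundary of the ample cone.

\begin{lem}\label{boundary}
Let $V$ be thin of amplitude $m$. Suppose that $L$ is semiample and that $L+tB$
is ample for small rational $t>0$. Write
$(L+tB)^m=c\,t^b(1+\gamma_1t+\gamma_2t^2+\cdots)$ with $c\neq0$. If
$\gamma_1\in\OO$, then all the $\gamma_j$ lie in $\OR$.
\end{lem}
\begin{proof}
Choose an ample class $A=L+\epsilon B$ and put $c_j=L^{m-j}A^j$. Expanding
$L+tB=(1-t/\epsilon)L+(t/\epsilon)A$, we see that $b$ is the least index with
$c_b\neq0$. We may assume $b<m$, and then $c_{b+1}/c_b\in\OO$. By Lemma
\ref{sum}, $c_j\neq0$ for all $j\geq b$. As $G\cap\OO\subset\OR$, it suffices
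to prove
\begin{equation*}
 c_jc_{j+2}/c_{j+1}^2\in\OO\qquad(b\leq j\leq m-2).
\end{equation*}
By descent we may assume $m=2$ and $j=0$. We may also assume
$c_1^2\neq c_0c_2$, and that $L,A$ span $N$.

The submodule generated by $V^{-2}$ is then a direct summand. A complement is
the sum of the odd part and the common kernel of $L$ and $A$ in $V^0$. This
summand is isomorphic to $V_x\otimes V_y$, where $V_x=F[x]/x^2$ and
$V_y=F[y]/y^2$, with $L=x+y$ and $A=\lambda x+\mu y$. Here $\lambda\mu\neq0$.
Its exterior square has the thin summand
$\mathrm{Sym}^2V_x\otimes\bigwedge^2V_y$, on which $A=\lambda L$. Thus
$\lambda\in G$, and similarly $\mu\in G$. With $g=\lambda/\mu$ we obtain
$c_0c_2/c_1^2=4g/(1+g)^2\in\OO$.
\end{proof}

\begin{lem}\label{limit}
Let $D\in1+t\OO[t]$, and let $T(t)$ be a square matrix over $F[t,1/D]$. If the
eigenvalues of $T(t)$ lie in $\OR$ for all small rational $t>0$, then so do
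those of $T(0)$.
\end{lem}
\begin{proof}
By interpolation, $D^n\det(z-T(t))\in\OO[t,z]$ for large $n$. So the
eigenvalues of $T(0)$ lie in $\OO$. Now apply $\chi$ and let $t$ tend to $0$.
\end{proof}

\section{Hermitian families}
\label{sec2}

\subsection{}\label{model}
Let an $\OR$-algebra $\A$ act on a finite-dimensional $F$-vector space $M$. A
\emph{model} of this action is a $\chi$-linear representation $\rho$ of $\A$ on
a complex vector space $\HH$ such that
\begin{equation*}
 \Tr(a|M)\in\OO,\qquad\Tr\rho(a)=\chi\Tr(a|M)\qquad(a\in\A).
\end{equation*}
Then $\chi$ also matches the characteristic polynomials.

We call a finite family of operators $T_j$ on $M$ \emph{Hermitian} if the
eigenvalues of $1\otimes H_0+\sum T_j\otimes H_j$ lie in $\OR$ for all
symmetric rational matrices $H_0,H_j$ of any size.

\begin{lem*}
The algebra generated by a Hermitian family has a model on a Hilbert space in
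which the $\rho(T_j)$ are self-adjoint.
\end{lem*}
\begin{proof}
Doubling the size, we may allow Hermitian matrices $H_j$ over $\Q(i)$. Then
$\Tr(\sum T_j\otimes H_j)^n$ is a polynomial in the entries of the $H_j$ with
coefficients in $\OO$. Looking at the monomials which correspond to a cycle of
length $n$, we see that every word in the $T_j$ has its trace in $\OO$. Traces
of words generate the invariants of tuples of matrices, and the complex points
of the quotient are the semisimple tuples \cite{P}. So there is a semisimple
tuple $\overline T$ of complex matrices whose traces of words are the images
under $\chi$.

Let $u\mapsto u^\dagger$ be the antilinear involution on matrices of
noncommutative complex polynomials which transposes, reverses words and fixes
the variables. We claim that $P(\overline T)$ has real spectrum whenever
$P=P^\dagger$. In degree at most $1$ this follows from the hypothesis by
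continuity. In higher degree we use the usual linearization by Schur
complements. Write $P=P_0+UDU^\dagger$, where $P_0=P_0^\dagger$ and $U$ have
smaller degree, and $D$ is a constant Hermitian matrix with $D^2=1$. By
induction,
\begin{equation*}
 \begin{pmatrix}P_0&nU\\ nU^\dagger&-n^2D\end{pmatrix}
\end{equation*}
has real spectrum at $\overline T$. Hence
$\det(z-P_0-n^2U(z+n^2D)^{-1}U^\dagger)$ has no nonreal zero. It converges to
$\det(z-P)$ as $n\to\infty$, and Hurwitz's theorem gives the claim.

In particular $\Tr u^\dagger(\overline T)$ is the conjugate of
$\Tr u(\overline T)$. Applying the claim to
$\left(\begin{smallmatrix}0&u\\u^\dagger&0\end{smallmatrix}\right)$ gives
$\Tr(uu^\dagger)(\overline T)\geq0$. By semisimplicity, the radical of the
trace form is the kernel of $u\mapsto u(\overline T)$. So $\dagger$ makes the
image a finite-dimensional $C^*$-algebra, and we can choose an inner product
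for which the $\overline T_j$ are self-adjoint. Finally, $\chi$ sends a
relation among the $T_j$ to an element of the radical. Thus
$T_j\mapsto\overline T_j$ defines a model.
\end{proof}

\begin{prop}\label{top}
Let $V$ be a Lefschetz module of amplitude $m$, and let $A$ be ample. For
$P_j\in\mathrm{Sym}^mN$, the operators $(A^m)^{-1}P_j$ on $V^{-m}$ form a
Hermitian family.
\end{prop}
\begin{proof}
We first show that the eigenvalues of a single $(A^m)^{-1}P$ lie in $\OR$. Let
$L_1,\dots,L_r$ be a basis of $N$. We may assume $m\geq1$ and $r\geq2$. Put
$\mathbf m=(m,\dots,m)\in\mathbb N^r$.

There is a smooth projective variety $Y$ of dimension $(r-1)m+1$, with ample
classes $\eta_1,\dots,\eta_r$, such that the monomials
$\eta^{\mathbf m-\alpha}$ for $|\alpha|=m$ are linearly independent as
functionals on divisors. Indeed, by Bertini's theorem some irreducible
subvariety of $(\PP^m)^r$ of this dimension contains linear subvarieties
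$Y_\alpha=\prod_a\PP^{m-\alpha_a}$ for all $\alpha$. Let $Y$ be a smooth
projective alteration of it \cite{dJ}, and let the $\eta_a$ be the pullbacks of
the hyperplane classes. A prime divisor which dominates $Y_\alpha$ pairs
nontrivially with $\eta^{\mathbf m-\beta}$ exactly when $\alpha=\beta$. A small
perturbation makes the $\eta_a$ ample.

Put $L_a(t)=A+tL_a$ and $\Theta_t=\prod_a(L_a(t)+\eta_a)^m$. The module
$V\otimes H^*(Y,F[\dim Y])$ has amplitude $rm+1$, and its extreme pieces are
$V^{\pm m}$. For a divisor $\zeta$ on $Y$ we have
\begin{equation*}
 \Theta_t\zeta=\sum_{|\alpha|=m}\ \prod_a\binom{m}{\alpha_a}\,
 (\zeta\cdot\eta^{\mathbf m-\alpha})\,L(t)^\alpha.
\end{equation*}
For small $t>0$ the $L_a(t)$ are ample and form a basis, so
$P=\Theta_t\zeta$ for some $\zeta$. Put $\Psi_t=\Theta_t(A+\eta_1)$. By Lemma
\ref{eigen}, the eigenvalues of $\Psi_t^{-1}P$ lie in $\OR$. The same lemma,
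applied to one factor at a time, gives $\det(\Psi_0^{-1}\Psi_t)\in\OO$. By
interpolation this determinant lies in $1+t\OO[t]$. Since $\Psi_0$ is a
positive rational multiple of $A^m$, Lemma \ref{limit} proves the assertion.

Now let $C$ be an elliptic curve and $n\geq2$. The odd cohomology $U$ of $C^n$
is a Lefschetz module of amplitude $n-1$, with lowest piece
$F^n\otimes H^1(C)$. A symmetric rational matrix $H$ defines a divisor class
$B_H$. The class $B_1$ is ample, and
\begin{equation*}
 (B_1^{n-1})^{-1}B_1^{n-2}B_H=\frac{\Tr H-H}{n-1}\otimes1.
\end{equation*}
Every symmetric rational matrix occurs on the right. The proposition follows by
applying the first assertion to $V\otimes U$.
\end{proof}

\section{Polarization of a perverse sheaf}
\label{sec3}

\subsection{}\label{sl2}
Let $V$ be a graded space with $\dim V^j=\dim V^{-j}$, and let $A$ be an
operator of degree $2$ which satisfies hard Lefschetz. Let $\Lambda_A$ be the
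unique operator of degree $-2$ with $[A,\Lambda_A]=j$ on $V^j$. Put
$w_A=e^Ae^{-\Lambda_A}e^A$. For a primitive vector $v\in V^{-j}$ we have
\begin{equation*}
 w_A(A^av/a!)=(-1)^aA^{j-a}v/(j-a)!.
\end{equation*}
Fix signs with $\sigma(j+2)=-\sigma(j)$, and define the \emph{Hodge star} by
$*_A=\sigma(j)w_A$ on $V^j$. For a lisse sheaf on a smooth variety we always
take the sign $(-1)^{n(n-1)/2}$ on $H^n$. If $B$ has degree $2$ and commutes
with $A$, then
\begin{equation}\label{dagger}
 B^\dagger:=*_A^{-1}B*_A=-\tfrac12(\ad\Lambda_A)^2B,\qquad
 A^\dagger=\Lambda_A.
\end{equation}

For any $B$ of degree $2$ and $j\geq1$, let
$\Phi_j(B)\colon V^{\leq-j}\to V^{\geq j}$ be the corresponding block of $e^B$.
Put $\nu=\dim V^{\leq-j}$. The extreme pieces of $\bigwedge^\nu V$, say in
degrees $\pm m$, are lines, and on them
\begin{equation}\label{det}
 \det\Phi_j(B)=B^m/m!.
\end{equation}
The operator $B$ satisfies hard Lefschetz if and only if all the $\Phi_j(B)$
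are invertible. One direction follows from (\ref{det}). For the other, a vector
in $V^{-j}$ killed by $B^j$ is killed by $\Phi_j(B)$.

For the rest of this section, $K$ is a pure perverse sheaf on a projective
scheme $X$, $V=H^*(X,K)$, and $A$ is ample.

\begin{lem}\label{segment}
Let $A'$ be ample, and let $\rho$ be a model of an algebra containing $A$, $A'$
and $\Lambda_A$. Let $Q$ be a sesquilinear form which pairs $\HH^j$ with
$\HH^{-j}$, and for which $\rho(A)$ and $\rho(A')$ are self-adjoint. Suppose
that $Q(x,\rho(*_A)y)$ is an inner product. Then $\rho(A')$ satisfies hard
Lefschetz, and $Q(x,*_{\rho(A')}y)$ is an inner product.
\end{lem}
\begin{proof}
Put $A_t=(1-t)\rho(A)+t\rho(A')$ for real $t\in[0,1]$. By (\ref{det}), the
determinant of $\rho(w_A)^{-1}\Phi_j(A_t)$ is a nonzero constant times
\begin{equation*}
 \sum_a\binom ma(1-t)^{m-a}t^a\,\chi(A^{m-a}A'^a/A^m).
\end{equation*}
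This is positive by Lemma \ref{eigen}, so $A_t$ satisfies hard Lefschetz. By
uniqueness, $\Lambda_{A_t}$ is self-adjoint for $Q$, and hence so is $w_{A_t}$.
Therefore $w_{A_0}^{-1}w_{A_t}$ is self-adjoint for the given inner product. It
is invertible, is continuous in $t$, and equals $1$ at $t=0$. So it is
positive.
\end{proof}

\subsection{}\label{fock}
For a product $C$ of $j$ divisor classes, put $\theta(C)=(\ad\Lambda_A)^jC$.
This operator has degree $0$.

\begin{lem*}
For every $n$, the algebra generated by the $\theta(C)$ with $j=1,2$, acting on
$V^n$, has a model on a Hilbert space in which they are self-adjoint.
\end{lem*}
\begin{proof}
Choose line bundles $B_1,\dots,B_r$ which span the divisor classes, and whose
squares span the products of two divisor classes. For $\nu\geq1$, let $M$ be
the lowest piece of $\bigwedge^\nu V$, in degree $-m$. We write $\widehat C$
for the derivation of $\bigwedge^\nu V$ induced by an operator $C$. Since
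$\widehat{\Lambda}_A$ kills $M$, we have
$\widehat{\theta(C)}=\widehat\Lambda_A^{\,j}\widehat C$ on $M$. By the
representation theory of $\mathfrak{sl}_2$, this is zero if $j>m$, and is
otherwise a rational multiple of
\begin{equation}\label{power}
 (\widehat A^{\,m})^{-1}\widehat A^{\,m-j}\widehat C.
\end{equation}
Let us show that the operators (\ref{power}) form a Hermitian family.

Over $X^\nu$, take the fiber product of the $r$ projective bundles
$\PP(\bigoplus_i\mathrm{pr}_i^*B_a)$, with tautological classes $\xi_a$. Its
cohomology with coefficients in $K^{\boxtimes\nu}$ is
$V^{\otimes\nu}[\xi_1,\dots,\xi_r]$ modulo the relations
$\prod_i(\xi_a-\mathrm{pr}_i^*B_a)$. These are symmetric in $i$. Replacing
$V^{\otimes\nu}$ by $\bigwedge^\nu V$ thus gives a Lefschetz module $W$. It has
amplitude $m+e$, where $e=r(\nu-1)$, and lowest piece $M$. In a product of
$m+e$ classes, the factor $\prod_a\xi_a^{\nu-1+j_a}$ acts as
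$\prod_ah_{j_a}(B_a)$. Here $h_j(B)$ is the complete symmetric function of the
$\mathrm{pr}_i^*B$. We have $\widehat B=h_1(B)$ and
$\widehat{B^2}=2h_2(B)-h_1(B)^2$. Hence each
$\widehat A^{\,m-j}\widehat C$ is given by a polynomial of degree $m+e$ in
divisor classes on $W$.

The class $A_t=\widehat A+t\sum\xi_a$ is ample for small $t>0$, and
\begin{equation*}
 A_t^{m+e}=t^e\Bigl(c_0\widehat A^{\,m}
 +c_1t\,\widehat A^{\,m-1}\sum_a\widehat B_a+\cdots\Bigr)
\end{equation*}
with $c_0,c_1\in\Q$ and $c_0>0$. Apply Lemma \ref{boundary} to
$\bigwedge^{\dim M}W$. Its hypothesis holds by Lemma \ref{eigen}. So the
determinant of the bracket lies in $1+t\OO[t]$, up to a constant factor.
Proposition \ref{top} for $A_t$ and Lemma \ref{limit} now show that
(\ref{power}) is a Hermitian family.

Taking $\nu=\dim V^{<n}$, we find that $\Tr(\theta(C)|V^{<n})\in\OR$. Taking
$\nu$ larger by one, we have $M=\det V^{<n}\otimes V^n$. On this space
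$\widehat{\theta(C)}$ is the sum of that scalar and $\theta(C)|_{V^n}$. We
conclude by Lemma \ref{model}.
\end{proof}

\begin{thm}\label{perv}
Let $K$ be a pure perverse sheaf on a projective scheme $X$, and let $A$ be
ample. The algebra generated on $H^*(X,K)$ by $\Lambda_A$ and the divisor
classes has a model $\rho$ with a sesquilinear form $Q$, pairing $\HH^j$ with
$\HH^{-j}$, such that the following holds. Every divisor class is self-adjoint
for $Q$. For every ample class $A'$, the operator $\rho(A')$ satisfies hard
Lefschetz, and $Q(x,*_{\rho(A')}y)$ is an inner product.
\end{thm}
\begin{proof}
Apply Lemma \ref{fock} to $X\times\PP^s$ and the class $A+h$, where $h$ is the
hyperplane class, in degrees $n=0,1$. For large $s$, the sum of these two
graded pieces contains each $V^j$ exactly once, as $V^jh^a$ with $0<a<s$. We
identify this sum with $V$.

The operator $\theta(h)$ acts by $s-2a$ on $V^jh^a$. So the projections onto
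the $V^j$ become orthogonal projections in the model. For a divisor class $B$
on $X$, formula (\ref{dagger}) gives
\begin{equation*}
 \theta(Bh)=-2B\Lambda_h+2\theta(B)\theta(h)-2B^\dagger h.
\end{equation*}
Its block from $V^jh^a$ to $V^{j+2}h^{a-1}$ is $-2a(s-a+1)B$, and the opposite
block is $-2B^\dagger$. These blocks are adjoint in the model. After rescaling
the inner product on each $\HH^j$, we get that $\rho(B^\dagger)$ is the adjoint
of $\rho(B)$ for all $B$.

Put $Q(x,y)=\langle x,\rho(*_A)^{-1}y\rangle$. By (\ref{dagger}), each
$\rho(B)$ is self-adjoint for $Q$. The last assertion is Lemma \ref{segment}.
\end{proof}

\section{Pullbacks and pushforwards}
\label{sec4}

\subsection{}
Fix a smooth projective variety $S$ and a pure lisse sheaf $\EE$ on it. For a
smooth projective variety $X$ over $S$, put
\begin{equation*}
 \V(X)=H^*(X,\EE)\oplus H^*(X,\EE^\vee).
\end{equation*}
All our operators preserve the two summands and the parity of the degree. We
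write $a^t$ for the transpose with respect to the Poincar\'e pairing.

A \emph{polarized system} consists of the following data:
\begin{itemize}
 \item finitely many such varieties $X$, possibly with repetitions;
 \item an $\OR$-algebra $\A$ of operators on $\bigoplus\V(X)$, which is stable
  under transposition and contains the projections onto the $\V^n(X)$;
 \item a model $\rho$ of its action on $\bigoplus H^*(X,\EE)$, on a space
  $\bigoplus\HH(X)$, with a sesquilinear form $Q$ such that
  $Q(\rho(a)x,y)=Q(x,\rho(a^t)y)$.
\end{itemize}
We require that each $X$ has an ample class $L$ such that $L,*_L\in\A$ and
$Q(x,\rho(*_L)y)$ is an inner product on $\HH(X)$. For these inner products,
\begin{equation}\label{adjoint}
 \rho(a^\dagger)\text{ is the adjoint of }\rho(a),\qquad\text{where }
 a^\dagger=*^{-1}a^t*.
\end{equation}
We call $X$ \emph{full} if $\A$ contains all its divisor classes. By Theorem
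\ref{perv}, any single $X$ forms a polarized system in which it is full.

\begin{lem}\label{full}
If $X$ is full, then the requirement above holds for every ample class $L'$ on
$X$.
\end{lem}
\begin{proof}
The trace of $a\in\A$ on the $\EE^\vee$-part is the trace of $a^t$ on the
$\EE$-part. So the characteristic polynomials of $a$ on the two parts are
conjugate after applying $\chi$, and their product has coefficients in $\OR$.
By Cayley--Hamilton, $a$ is invertible in $\A$ as soon as $\rho(a)$ is
invertible.

By Lemma \ref{segment}, it follows that $\A$ contains the inverses of the hard
Lefschetz isomorphisms for $L'$. These inverses, $L'$ and the degree
projections generate $\Lambda_{L'}$ \cite[1.4]{Kl}. Hence $*_{L'}\in\A$, and
positivity follows from Lemma \ref{segment}.
\end{proof}

\subsection{}\label{peel}
We consider two situations, in both of which $r\geq1$.
\begin{enumerate}
 \item[(a)] The map $\pi\colon\widetilde X\to X$ is the blow-up of a smooth
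  subvariety $i\colon Z\to X$ of codimension $r+2$. Let
  $j\colon D\to\widetilde X$ be the exceptional divisor and $p\colon D\to Z$
  the projection. Put $\iota=j_*p^*$, $\xi=-[D]$ and $\varepsilon=-1$.
 \item[(b)] The map $p\colon\widetilde X\to Z$ is the projective bundle of a
  vector bundle of rank $r+1$. Put $\iota=p^*$, $\xi=c_1(\OO_{\widetilde X}(1))$
  and $\varepsilon=1$. In this case, ignore everything below which involves $X$
  or $\pi$.
\end{enumerate}
Put $\kappa=\iota^t$. We have
\begin{equation}\label{blocks}
 \V(\widetilde X)=\pi^*\V(X)\oplus\bigoplus_{a=0}^r\xi^a\iota\V(Z).
\end{equation}
Moreover $\kappa\xi^a\iota=0$ for $a<r$, $\kappa\xi^r\iota=\varepsilon$,
$\kappa\pi^*=0$ and $\xi\pi^*=-\iota i^*$. In particular
$i^*=\kappa\xi^{r+1}\pi^*$.

\begin{lem*}
A polarized system in which $\widetilde X$ is full can be enlarged by the
varieties $X,Z$ and the maps $\pi^*,\iota$. In case {\normalfont(a)}, $X$ is
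full, and the system contains $i^*$ and the restrictions to $Z$ of the divisor
classes of $X$. In case {\normalfont(b)}, $Z$ is full.
\end{lem*}
\begin{proof}
Let $L$ be ample on $X$ in case (a), and on $Z$ in case (b). Let $*_X$ and
$*_Z$ be the Hodge stars for $L$. The class $L+t\xi$ is ample for small $t>0$,
and its Hodge star $*_t$ is a rational function of $t$.

First we rescale. Put $t=s^2$. Let $g_s$ act by $s^{r-2a}$ on
$\xi^a\iota\V(Z)$ and trivially on $\pi^*\V(X)$. From (\ref{blocks}) we get
\begin{equation}\label{rescale}
 g_s(L+s^2\xi)g_s^{-1}=L+\xi_0+s^2C+O(s^3).
\end{equation}
Here $\xi_0$ sends $\xi^a\iota z$ to $\xi^{a+1}\iota z$ for $a<r$, and kills
the remaining blocks. The operator $C$ is multiplication by a divisor class of
$Z$ on the block $a=r$, and is zero on the other blocks. The terms which
connect $\V(X)$ with $\V(Z)$ have order $s^{r+2}$. The operator $L+\xi_0$
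satisfies hard Lefschetz, since it is the Lefschetz operator of
$X\sqcup(Z\times\PP^r)$.

Next we show that the Laurent coefficients of $*_t$ at $t=0$ lie in $\A$. By
(\ref{rescale}),
\begin{equation*}
 \det\Phi_j(L+t\xi)=c\,t^b(1+\gamma_1t+\cdots),\qquad c\neq0,
\end{equation*}
where $\gamma_1$ is the logarithmic derivative of $\det\Phi_j$ at $L+\xi_0$ in
the direction $C$. This is a rational combination of traces on $\V(Z)$ of words
in $L$, $\Lambda_L$ and a divisor class. So $\gamma_1\in\OO$ by Theorem
\ref{perv} for $Z$. By (\ref{det}) and Lemma \ref{boundary}, the bracket lies
in $1+t\OR[t]$.

The poles of $*_t$ are among the zeros of these determinants. Hence
$t^n\delta(t)*_t$ is a polynomial for some $n$ and some
$\delta\in1+t\OR[t]$. Its values at small rational $t>0$ lie in $\A$ by Lemma
\ref{full}. By interpolation so do its coefficients, and therefore so do the
Laurent coefficients of $*_t$.

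Now $g_s*_tg_s^{-1}$ is regular at $s=0$, and its value there is the Hodge star
of $L+\xi_0$. The most singular block of $*_t$ is thus the one from $a=r$ to
$a=0$. We have $w_{L+\xi_0}(\xi^r\iota z)=(-1)^rr!\,\iota w_Lz$. The signs
$\sigma$ on the degrees of $y$ and of $\kappa y$ differ by the factor
$(-1)^r\varepsilon$. This gives
\begin{equation}\label{leading}
 *_t=r!\,t^{-r}\,\iota*_Z\kappa+O(t^{1-r}),\qquad
 \pi_**_t\pi^*=*_X+O(t).
\end{equation}

Let $\mathcal Z$ be the set of operators $u$ on $\V(Z)$ with
$\iota u\kappa\in\A$. It is stable under products, because
$\kappa\xi^r\iota=\varepsilon$. It contains $*_Z$, and hence $*_Z^4=1$. So it
contains the entries of the matrix
$\Gamma=(\kappa\xi^{a+b}\iota)_{0\leq a,b\leq r}$. This matrix is
antitriangular with $\varepsilon$ on the antidiagonal, so it is invertible over
$\mathcal Z$. Therefore
\begin{equation*}
 1-\pi^*\pi_*=\sum_{a,b}\xi^a\iota\,(\Gamma^{-1})_{ab}\,\kappa\xi^b\in\A.
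\end{equation*}

Thus $\pi^*$ and $\iota$ identify $\V(X)$ and $\V(Z)$ with the images of the
idempotents $\pi^*\pi_*$ and $\varepsilon\iota\kappa\xi^r$ of $\A$. We extend
$\A$ and $\rho$ by splitting these idempotents. On the new summands we put
\begin{equation*}
 Q(x,x')=Q(\rho(\pi^*)x,\rho(\pi^*)x'),\qquad
 Q(z,z')=\varepsilon\,Q(\rho(\iota)z,\rho(\xi^r\iota)z').
\end{equation*}
Then $\rho(\pi_*)$ and $\rho(\kappa)$ are adjoint for $Q$ to $\rho(\pi^*)$ and
$\rho(\iota)$, and the new forms are nondegenerate.

The enlarged algebra contains $*_X$ and $*_Z$. The form $Q(y,\rho(*_t)y')$ is
an inner product for small rational $t>0$. Letting $t$ tend to $0$ in
(\ref{leading}), we see that $Q(x,\rho(*_X)x')$ and $Q(z,\rho(*_Z)z')$ are
Hermitian and positive semidefinite. Being nondegenerate, they are inner
products. The remaining assertions follow from the projection formula.
\end{proof}

\begin{prop}\label{diagram}
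Let finitely many smooth projective varieties over $S$ and finitely many
$S$-morphisms $f$ between them be given. Then there is a polarized system which
contains all the $f^*$, and in which all these varieties are full.
\end{prop}
\begin{proof}
Take two copies of each variety. Let each given morphism go from a first copy
to a second copy, and add the identity morphisms to the list. We thus have
varieties $X_\alpha$ and morphisms $f\colon X_\alpha\to X_\beta$ with
$\alpha\neq\beta$.

Embed the $X_\alpha$ into linearly independent subspaces of a large projective
space $\PP$. They become disjoint subvarieties of $S\times\PP$ of codimension
at least $3$. Let $Y$ be the blow-up along their union, and let
$\iota_\alpha\colon\V(X_\alpha)\to\V(Y)$ be the map given by the exceptional
divisor.

For each $f$, let $p\colon C_f\to X_\alpha$ be the $\PP^1$-bundle whose fiber
over $x$ is the line in $\PP$ joining $x$ and $f(x)$. It maps to $S\times\PP$.
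The scheme-theoretic inverse images of $X_\alpha$ and $X_\beta$ are two
sections of $p$, and those of the other centers are empty. So the map lifts to
$g_f\colon C_f\to Y$, transversally to the exceptional divisors. Base change
gives
\begin{equation}\label{join}
 p_*g_f^*\iota_\alpha=1,\qquad p_*g_f^*\iota_\beta=f^*.
\end{equation}

Let $\Pi$ be a product of projective spaces. For suitable $\Pi$, we can lift
the $g_f$ to disjoint embeddings $C_f\to Y\times\Pi$ of codimension at least
$3$, such that every divisor class of $C_f$ comes from $\Pi$. Let $\widehat Y$
be the blow-up along their union.

Start with the polarized system formed by $\widehat Y$ alone, and apply Lemma
\ref{peel} repeatedly. Undoing the last blow-ups adds $Y\times\Pi$ and the
$C_f$, all of them full. Removing the factors of $\Pi$ adds $Y$ and the maps
$g_f^*$. Undoing the blow-ups which define $Y$ adds the $X_\alpha$ and the
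$\iota_\alpha$. Finally, each bundle $C_f$ adds a full copy of $X_\alpha$ and
the map $p_*$.

By (\ref{join}), the system contains the maps $f^*$. It also contains the
identity maps between all the copies of a given variety, in both directions by
transposition. We keep one full copy of each.
\end{proof}

\section{Construction of the archimedean cohomology}
\label{sec5}

\subsection{}
We regard an irreducible sheaf $E$ and its dual $E^\vee$ as distinct letters,
even when they are isomorphic. We write $S_E$ for the variety which carries
them.

Define a $\Q$-linear category $\M$ as follows. An object is a triple
$(X,\E,L)$, where $\E$ is a coefficient and $L$ is ample. Each basic operation
acts on both summands of $H^*(X,\E)\oplus H^*(X,\E^\vee)$. A morphism is a
rational combination of composites of these actions, for arbitrary ample
classes. For a morphism $u$, we write $\overline u$ for the morphism between
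the dual coefficients obtained by exchanging the two summands.

The degree projections and the Hodge stars are morphisms. The product of
varieties and the K\"unneth isomorphism make $\M$ monoidal. Here
$\Lambda_L\otimes1$ is a morphism because
\begin{equation}\label{product}
 \Lambda_{L+tL'}=\Lambda_L\otimes1+t^{-1}\,1\otimes\Lambda_{L'}.
\end{equation}
As symmetry we take the flip without Koszul signs.

Put $h(x,y)=\int x\cup*_Ly$. This form is $(-1)^n$-symmetric in degree $n$, and
it is multiplicative under the K\"unneth isomorphism. Let
$u^\dagger=*^{-1}u^t*$ be the transpose with respect to $h$. This involution
preserves $\M$, commutes with tensor products and inverts the symmetry. The
form $h$ is itself a morphism
$(X,\E,L)\otimes(X,\E^\vee,L)\to\mathbf 1$, and $h^\dagger$ is the inverse
copairing. So $\M$ is rigid, and its categorical trace is given by the ordinary
traces on the two summands.

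\begin{prop}\label{positive}
Let finitely many morphisms of $\M$ be given. The algebra generated by them and
their images under $\dagger$, acting on the spaces $H^*(X,\E)$, has a model on
Hilbert spaces in which $\dagger$ is the adjoint.
\end{prop}
\begin{proof}
We may assume that the morphisms are basic operations. For each $E$, these
preserve the number of factors $E$ minus the number of factors $E^\vee$. So we
may assume that this difference is the same for all the objects involved.
Choose $a_E$ slots of type $E$ and $b_E$ slots of type $E^\vee$, where $a_E$
and $b_E$ are large and have this difference. Let
$S=\prod_ES_E^{a_E+b_E}$, and let $\EE$ be the corresponding external tensor
product.

A \emph{placement} of an object assigns to its factors distinct slots of the
right types, and matches the remaining slots in pairs $(E,E^\vee)$. It defines
a variety $X^\sharp=X\times\prod S_E$ over $S$. There is one factor $S_E$ for
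each pair, and it maps diagonally to the two slots. We give $X^\sharp$ a
product polarization.

Since $E$ is irreducible, $H^0(S_E,E\otimes E^\vee)$ is the line spanned by the
identity. Multiplying by these classes embeds
$H^*(X,\E)\oplus H^*(X,\E^\vee)$ into $\V(X^\sharp)$. This embedding multiplies
$h$ by a positive rational number. Its image is the part of degree $0$ in the
new factors. By (\ref{product}), the projection onto this image belongs to any
polarized system in which $X^\sharp$ is full, and it is fixed by $\dagger$.

By Proposition \ref{diagram} and (\ref{adjoint}), it remains to express our
maps through pullbacks over $S$, Lefschetz operators and $\dagger$. We must do
this for the basic operations, and for the identity map between two placements
of one object. For $f^*$, $f_*$, $L$ and $\Lambda_L$ it is clear. Insertion
along $g\colon X\to S_E$ is the pullback by the graph $X\to X\times S_E$, and
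it fills one matched pair of slots. Contraction is its image under $\dagger$. A
permutation of factors is a change of placement.

Any two placements are connected by moves of two kinds. The first moves a
factor $g^*E$, or likewise $g^*E^\vee$, from a slot $u$ to a slot $v$ in a
matched pair $(v,v')$. To realize it, insert along $g$ at $(v,v')$ and contract
at $(u,v')$. The composite is the identity. The second move replaces the pairs
$(u,u'),(v,v')$ by $(u,v'),(v,u')$. To realize it, insert along a constant map
at the old pairs and contract at the new ones. The composite is multiplication
by the rank of $E$.
\end{proof}

\subsection{}
We now prove assertions 1--3 of the main theorem. For an endomorphism $u$ in
$\M$, put $\tr u=\chi\Tr(u|H^*(X,\E))$. This is defined by Proposition
\ref{positive}. Extend $\tr$ linearly and $\dagger$ antilinearly to
$\M\otimes_\Q\C$.

Call $u$ \emph{null} if $\tr(vu)=0$ for all $v$. As $\M$ is rigid, the null
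morphisms form a tensor ideal. Let $\overline\M$ be the quotient, completed
under direct sums and images of projections. By Proposition \ref{positive}, the
form $\tr(v^\dagger u)$ is positive definite on its morphism spaces. These
spaces are finite-dimensional, because the dimensions of the models are fixed.
We have $\mathrm{End}(\mathbf 1)=\C$, and every nonzero object has positive
categorical dimension.

We apply the theorem of Doplicher and Roberts \cite{DR}, in the form given in
\cite{Mu}. It concerns a rigid symmetric tensor $C^*$-category with unitary
symmetry, with direct sums and subobjects, with $\mathrm{End}(\mathbf 1)=\C$,
and with positive categorical dimensions. It provides a faithful symmetric
tensor $*$-functor $\omega$ to finite-dimensional Hilbert spaces. We put
\begin{equation*}
 H^*_\infty(X,\E)=\omega(X,\E,L).
\end{equation*}
The identity maps identify these spaces for different $L$, and the degree
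projections grade them. Since $\omega$ preserves traces, assertion 1 holds.

Define $J$ by
\begin{equation*}
 \langle x,y\rangle=\omega(h)(x\otimes Jy)=\int x\cup*_LJy.
\end{equation*}
For a morphism $u$ of $\M$ we have
$h(u^\dagger\otimes1)=h(1\otimes\overline u)$. This gives
$J\omega(u)=\omega(\overline u)J$. In particular $J$ preserves degrees and does
not depend on $L$. It commutes with the K\"unneth isomorphisms, because $h$ and
the inner products are multiplicative.

Since $h^\dagger$ is the inverse copairing of $h$, the map $J$ is antiunitary.
In degree $n$ we obtain
$\langle x,y\rangle=\langle Jy,Jx\rangle=(-1)^n\langle J^2x,y\rangle$, which
proves assertion 2. Assertion 3 is the inequality $\langle x,x\rangle>0$ for a
primitive class.

\subsection{}\label{frob}
Let us make assertion 4 precise and prove it. Suppose that $X$ and $E$ come
from $\mathbb F_q$, with $E$ pure over $\mathbb F_q$ and irreducible over $k$.
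Let $\Fr\colon X\to X$ be the $k$-linear Frobenius. The Frobenius structure is
a generator $\phi$ of the line
\begin{equation*}
 I=H^0(X,E\otimes\Fr^*E^\vee),
\end{equation*}
which we view as a direct summand of an object of $\M$.

Let $Y$ be a smooth projective variety over $X$ defined over
$\mathbb F_{q^a}$, for instance a point. Pullback, cup product and contraction
give a morphism $I^{\otimes a}\otimes H^n(Y,E)\to H^n(Y,E)$. Its value at
$\phi^{\otimes a}$ is the Frobenius of $Y$.

\begin{prop*}
There is $\phi_\infty\in\omega(I)$ such that, for all $Y$ and $n$, the value of
this morphism at $\phi_\infty^{\otimes a}$ has as characteristic polynomial the
image under $\chi$ of the $\ell$-adic one.
\end{prop*}
\begin{proof}
For $u\colon I^{\otimes b}\to\mathbf 1$, put
$\alpha(u)=u(\phi^{\otimes b})\in F$. The traces of powers of Frobenius are of
this form. It thus suffices to find $\phi_\infty$ with
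$\omega(u)(\phi_\infty^{\otimes b})=\chi\alpha(u)$ for all $u$.

The determinant on one stalk is a morphism
$\delta\colon I^{\otimes e}\to\mathbf 1$ with $e>0$ and
$\alpha(\delta)\in\overline\Q^\times$. The inverse transpose $\phi^\vee$ of
$\phi$ has the inverse determinant, and $h(\phi,\phi^\vee)\in\Q_{>0}$. Hence
$\delta\delta^\dagger\in\Q_{>0}$, and $\delta$ is invertible.

The endomorphism $u^{\otimes e}(\delta^{-1})^{\otimes b}$ of $\mathbf 1$ has
$\ell$-adic trace $\alpha(u)^e/\alpha(\delta)^b$. It follows that
$\alpha(u)\in\OO$, and that the linear extension of $\chi\alpha$ vanishes
exactly on the null morphisms.

The graded ring
$\bigoplus_b\mathrm{Hom}_{\overline\M}(I^{\otimes b},\mathbf 1)$ is a
polynomial ring in one variable, because $I$ is invertible of finite order.
Both $\chi\alpha$ and evaluation at a nonzero vector of $\omega(I)$ are
characters of this ring which do not kill the generator. So they agree after we
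rescale the vector.
\end{proof}

\section{Examples}
\label{sec6}

\subsection*{Constant coefficients}
\subsection{}
For the empty tensor product, $H^*_\infty(X)$ is a Weil cohomology. It takes
values in graded complex vector spaces with an antilinear map $J$ of square
$(-1)^n$, which is the form predicted in \cite[\S9]{Sc}. For any coefficient
$\E$, the space $H^*_\infty(X,\E)$ is a module over $H^*_\infty(X)$.

\subsection*{Cycles with coefficients}
\subsection{}
Let $E$ be a pure lisse sheaf on a smooth projective variety $X$ of dimension
$2e$. Let $g\colon Z\to X$ be a morphism from a smooth projective scheme of
pure dimension $e$, which may be disconnected. Choose ample classes $L$ on $X$
and $L_Z$ on $Z$, and let $P$ be the projection of $H^{2e}(X,E)$ onto its
primitive part. The operator
\begin{equation*}
 T=(-1)^e(L_Z^e)^{-1}g^*Pg_*\quad\text{on }H^0(Z,E)
\end{equation*}
is the intersection matrix of the primitive parts of the cycles on $Z$ with
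coefficients in $E$.

\begin{prop*}
Every eigenvalue $\lambda$ of $T$ lies in $\OO$ and satisfies
$\chi(\lambda)\geq0$.
\end{prop*}
\begin{proof}
As $E$ is semisimple, we may assume that it is irreducible. With $u=Pg_*$ we
have $T=u^\dagger u/e!$, so $\omega(T)$ is a positive semidefinite operator.
\end{proof}

\subsection*{Holonomy}
\subsection{}
Let $E$ be a pure lisse sheaf on a smooth projective variety $X$. Suppose that
$E$ becomes constant on a smooth projective variety $Z\to X$. Then any two
points $x,y\in Z$ give a parallel transport $E_x\to E_y$. Compose such maps
along closed chains of varieties $Z$ which start at a fixed point $s\in X$. We
obtain a group $\Gamma\subset\mathrm{GL}(E_s)$. For a polarized variation of
Hodge structure the analogous group preserves the Hodge metric. The following
is the $\ell$-adic counterpart.

\begin{prop*}
The function $\gamma\mapsto\chi(\Tr\gamma)$ is defined on $\Gamma$, and it is
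the character of a unitary representation. In particular, every eigenvalue
$\lambda$ of an element of $\Gamma$ satisfies $|\chi(\lambda)|=1$.
\end{prop*}
\begin{proof}
We may assume that $E$ is irreducible. Let $r_x\colon H^0(Z,E)\to E_x$ be the
restriction, and put $v=L_Z^{\dim Z}/(\dim Z)!$. The definition of $h$ gives
$v\,r_x^\dagger r_x=1$. So the parallel transport
$r_yr_x^{-1}=v\,r_yr_x^\dagger$ is a morphism of $\M$, and $\omega$ sends it to
a unitary map.
\end{proof}

\end{document}
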